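# Convexity of mass and Bridgeland's conjecture for K3 surfaces of Picard rank two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bridgeland conjectured that the distinguished component of the stability manifold of a projective K3 surface is simply connected and preserved by all derived autoequivalences. This determines the autoequivalence group. The conjecture was known in Picard rank one. We prove it, together with contractibility, for every K3 surface of Picard rank two. We also prove it for every K3 surface whose algebraic Mukai lattice contains no root system $A_2$, a class that includes surfaces of each Picard rank up to ten.

## 1. Introduction

Let $X$ be a complex projective K3 surface of Picard rank $\rho$, and let $\mathcal D=D^b(X)$. Mukai and Orlov determined when two K3 surfaces are derived equivalent. Stellari [St] showed that Fourier–Mukai partners are permuted by a finite group acting on the moduli space, and found its fixed divisors, whose very general points have $\rho=2$.

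The basic remaining problem is to determine the equivalences themselves, that is, the group $\operatorname{Aut}\mathcal D$. By Huybrechts–Macrì–Stellari [HMS2], its image in cohomology is the group $O^+$ of orientation-preserving Hodge isometries of the Mukai lattice. The kernel $\operatorname{Aut}^0\mathcal D$ is the subject of Bridgeland's conjecture.

Let $N=\mathbb Z\oplus NS(X)\oplus\mathbb Z$, with the Mukai pairing $(\ ,\ )=-\chi$ of signature $(2,\rho)$. A *root* is a class $\delta\in N$ with $\delta^2=-2$. Consider the vectors of $N_{\mathbb C}$ whose real and imaginary parts span a positive plane, and take the component containing $e^{i\omega}$ for $\omega$ ample. Let $\Omega_0$ be the complement in it of all the hyperplanes $\delta^\perp$. Bridgeland [Br2, Theorem 1.1] constructed a component $\Sigma=\operatorname{Stab}^\dagger(X)$ of the stability manifold and proved that $\Sigma\to\Omega_0$ is a Galois covering. Its group is the stabilizer of $\Sigma$ in $\operatorname{Aut}^0\mathcal D$.

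**Conjecture** ([Br2, Conjecture 1.2]). *$\Sigma$ is simply connected and is preserved by $\operatorname{Aut}\mathcal D$.*

Bayer and Bridgeland [BB] proved this for $\rho=1$. Analogues are known for generic non-projective and generic twisted K3 surfaces [HMS1], and for local models [IUU, BT]. To my knowledge, the conjecture was not known for any projective K3 surface with $\rho\ge2$.

**Theorem 1.1.** *Suppose that*

1. *$\rho\le 2$, or*
2. *$N$ contains no two roots with $(\delta,\delta')=1$.*

*Then $\Sigma$ is contractible and is preserved by $\operatorname{Aut}\mathcal D$. Consequently there is an exact sequence*
$$1\longrightarrow\pi_1(\Omega_0)\longrightarrow\operatorname{Aut}D^b(X)\longrightarrow O^+\longrightarrow1,$$
*and $\Omega_0$ is a classifying space for the torsion-free group $\operatorname{Aut}^0\mathcal D$.*

Condition 2 holds whenever $D^2\equiv0\pmod 4$ for all $D\in NS(X)$. Indeed, a root $(r,D,s)$ then has $r$ and $s$ odd, so any two roots pair evenly. Examples are the very general $(2,2,2)$-surface in $(\mathbb P^1)^3$, and the K3 cover of a very general Enriques surface, for which $NS=U(2)\oplus E_8(-2)$. Primitive sublattices of the latter lattice give examples of every rank up to ten.

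**Method.** Bayer and Bridgeland decrease the spread of the phases of a point object. We use its *mass* instead. Mass is convex along geodesics of the period domain, in analogy with Wolpert's theorem on geodesic length [Wo]. A refinement of Mukai's lemma shows that the mass of a point object has no critical points. The main work is to carry these two facts across the hyperplanes $\delta^\perp$, in the CAT(0) completion studied by Allcock [Al].

I do this only for the root systems allowed by Theorem 1.1. The conjecture for arbitrary $X$ is not proved here. From now on we assume condition 1 or 2.

## 2. Mass on the completed period domain

We use the basic theory of [Br1, Br2]. Stability is an open condition, and stable objects have $v^2\ge-2$. Conversely, for $\sigma\in\Sigma$, every nonzero $v$ with $v^2\ge-2$ is the class of a $\sigma$-semistable object. This is [BM, Theorem 2.15] for generic $\sigma$, and follows in general because semistability is closed. "HN" means Harder–Narasimhan.

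### 2.1. The space $Y$

Let $\mathbb D$ be the symmetric space of positive planes $P\subset N_{\mathbb R}$. For $P\in\mathbb D$, let $R$ be the finite root system of roots orthogonal to $P$. Either $R$ has type $A_1^k$ with $k\geq 0$, or $\rho=2$ and $R$ has type $A_2$. Points of type $A_2$ are isolated in $\mathbb D$. Let $\mathbb D_0$ be the locus where $R=\emptyset$.

The forms $(\ ,\ )$ on $P$ and $\chi$ on $P^\perp$ define a Hermitian norm $|\cdot|$ on $N_{\mathbb C}$. A central charge is *normalized* if it equals $(e_1,-)+i(e_2,-)$ for an orthonormal basis $e_1,e_2$ of $P$. Then $|Z(v)|=|v_P|$, where $v_P$ is the projection to $P$. Since $|v|^2=2|v_P|^2-v^2$, for any central charge $Z_0$ over $P$ there is $c>0$ such that
$$|Z(v)|\ge c|v|\qquad\text{for $Z$ near $Z_0$ and all }v\in N\setminus R\text{ with }v^2\ge-2. \tag{2.1}$$

Tangent vectors at $P$ are complex linear forms $\xi$ vanishing on $P$, with their Hermitian norm. For a suitable basis, a geodesic has the form
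$$e_j(t)=\cosh(\lambda_jt)e_j+\sinh(\lambda_jt)e_j',\qquad e'_j\in P^\perp.$$

The quotient $M=\Sigma/\widetilde{GL}{}_2^+(\mathbb R)$ is a covering of $\mathbb D_0$, and $\Sigma\to M$ is a bundle with contractible fibre. Let $Y_0$ be the universal cover of $M$, and let $Y$ be its metric completion.

**Proposition 2.1** (Allcock, Panov–Petrunin). *$Y$ is CAT(0), and $Y_0$ is contractible.*

*Proof.* The fundamental group of the local complement at $P$ injects into $\pi_1(\mathbb D_0)$. Indeed, it maps isomorphically to the fundamental group of the complement of the hyperplanes through $P$, by the exponential map. So the tangent cone $T$ at a point $y\in Y$ over $P$ is the completion of the universal cover $T_0$ of $\{\xi:\xi(\delta)\ne0\text{ for all }\delta\in R\}$.

By [Al, Theorem 1.3], it suffices that these complements be aspherical and these cones be CAT(0). Asphericity is classical. In type $A_1^k$ we have $T=\mathbb C^{\rho-k}\times K^k$, where $K$ is the flat cone of infinite angle, so $T$ is CAT(0). In type $A_2$, $T$ is CAT(0) by [PP, §1]. ∎

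We call the points of $T_0$ and $Y_0$ *regular*. Near $y$, a geodesic through $y$ consists of two radial segments $\exp(t\xi_\pm)$. The unit vectors $\xi_\pm\in T$ are *opposite*, meaning that the segment between them passes through the apex.

### 2.2. Mass and its gradient

If $E$ has HN factors $A_j$ of phases $\phi_j$, put
$$m(E)=\sum_j|Z(A_j)|,\qquad w(E)=\sum_j e^{-i\pi\phi_j}v(A_j)\in N_{\mathbb C}.$$
Thus $m=Z(w)$. Using normalized central charges, we get a function $m_E$ on $Y_0$, and
$$m_E\le\sqrt2\,|w_P|. \tag{2.2}$$

**Lemma 2.2.** *Along a real analytic path in $\Sigma$, the mass is $C^1$, with derivative $\operatorname{Re}\dot Z(w)$. The function $m_E$ is convex along geodesics contained in $Y_0$.*

*Proof.* On a compact interval the mass is bounded. By (2.1), only finitely many classes then occur among the stable factors of $E$. The HN filtration can change only at the isolated parameters where two of these classes become aligned.

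Between such parameters, $m=\sum|Z_t(A_j)|$ has derivative $\operatorname{Re}\dot Z(w)$. At such a parameter, the nearby filtrations refine the given one, so $w$ is continuous. This proves the first assertion.

Along a geodesic, $Z_t(A_j)=z_1+iz_2$ with $\ddot z_l=\lambda_l^2z_l$. Hence $|Z_t(A_j)|$ is convex. A piecewise convex $C^1$ function is convex. ∎

### 2.3. Limit slicings

Fix $y\in Y$, a normalized $Z_0$ over its plane $P$, and $\xi\in T_0$. The radial geodesic gives stability conditions $\sigma_t$ with $Z_t=Z_0+t\xi+O(t^2)$, chosen continuously in $\xi$.

For small $t$, the function $|Z_t(\delta)|$ increases for each $\delta\in R$. With (2.1), this bounds $\frac d{dt}\log m(E)$ from below, so the mass stays bounded as $t\to0$. As in Lemma 2.2, the HN filtration and the stable factors of $E$ are then constant for small $t$.

Call these stable factors the *constituents* of $E$. A constituent is *light* if its class lies in $R$, and *heavy* otherwise. Grouping HN factors by limiting phase defines a slicing $\mathcal P_\xi$, whose vector $w_\xi(E)$ is the limit of $w(E)$. The arc $Z_0+t\xi$ gives the same slicing.

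Let $\Theta$ be the countable set of phases of the nonzero numbers $Z_0(v)$, $v\in N$. The limit slicings have three properties.

**(L1)** Suppose $\xi$ moves so that all phases $\frac1\pi\arg\xi(\delta)$, $\delta\in R$, have velocity in an interval $[a,b]\ni0$. Then the extreme phases $\phi^\pm_\xi(E)$ have velocity in $[a,b]$.

Indeed, by (2.1) the phases of all other stable classes have velocity $O(t)$.

**(L2)** For $s\notin\Theta$, the truncation $E_{>s}$ changes with $\xi$ only by extensions with light objects. Hence the heavy phases of $E$ and the projection of $w_\xi$ to $R^\perp$ are independent of $\xi$.

Indeed, a factor of phase $s$ has $Z_0=0$. For nearby $\xi$, its constituents have phases near $s$, so they also have $Z_0=0$.

**(L3)** Put $m_E(y)=Z_0(w_\xi)$ and $f(\xi)=\operatorname{Re}\xi(w_\xi)$. Then $f(\xi)$ is the derivative of $m_E$ at $y$ in the direction $\xi$, and
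$$f(\xi)\ge-C|\xi|,\qquad m_E(\exp\xi)\ge m_E(y)+f(\xi)\quad\text{for small }|\xi|. \tag{2.3}$$

The first inequality holds because light constituents contribute positively, while the heavy ones satisfy $\sum|v|\le m_E(y)/c$. The second is convexity along the radial segment.

Thus $m_E$ is now defined on all of $Y$, and is the lower semicontinuous envelope of $m_E|_{Y_0}$. We likewise extend $f$ to $T$ as a lower semicontinuous envelope. Then (2.3) holds on $T$.

### 2.4. Test objects

Fix $\Phi\in\operatorname{Aut}^0\mathcal D$. Choose a countable algebraically closed field $k_0\subset\mathbb C$ over which $X$ and the Fourier–Mukai kernel of $\Phi$ are defined. Put $X^\circ=X(\mathbb C)\setminus X(k_0)$. A *test object* is a nonempty finite direct sum of objects $\Phi(\mathcal O_p)$ with $p\in X^\circ$, repetitions allowed. Its class is a positive multiple of the isotropic vector $(0,0,1)$, so its mass is positive on $Y$.

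Any $\gamma\in\operatorname{Aut}(\mathbb C/k_0)$ acts on $\mathcal D$ by an exact semilinear autoequivalence. It acts trivially on $N$ and fixes Bridgeland's geometric stability conditions $\sigma_{\beta,\omega}$. It therefore acts on $\Sigma$ as a deck transformation with a fixed point, hence trivially.

So $\gamma$ fixes all limit slicings. It also fixes each stable spherical object, since such an object is determined by its class and phase.

Given a test object $E$, choose $\gamma$ moving the finite set of points $p$ off itself. Then
$$\operatorname{Hom}^*(E,\gamma E)=0.$$
We call $F=\gamma E$ a *twin* of $E$. All the numerical invariants of $E$ used below agree with those of $F$.

## 3. A refinement of Mukai's lemma

Fix any slicing, and let $E,F$ have HN factors $A_i,B_j$. In a dg enhancement, write $E$ and $F$ as twisted complexes on their factors. Filtering by $\phi(B_j)-\phi(A_i)$ gives a spectral sequence, compatible with composition,
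$$\bigoplus_{i,j,n}\operatorname{Hom}(A_i,B_j[n])\Longrightarrow\operatorname{Hom}^*(E,F).$$
Give the displayed summand the *weight* $x=\phi(B_j)+n-\phi(A_i)$. By Serre duality, $0\le x\le2$. Each differential raises weight by $1+\ell$ for some $\ell>0$.

We use the usual barcode normal form of a filtered complex. The first page has a homogeneous basis in which each element either *survives* or cancels with exactly one other. Record a cancelling pair of weights $x$ and $x+1+\ell$ by the *bar* $[x,x+\ell]\subset[0,1]$. Summing $e^{i\pi x}$ over the basis gives
$$\chi\big(w(E),\overline{w(F)}\big)=\sum_{\text{survivors}}e^{i\pi x}\;-\;i\pi\sum_{\text{bars }I}\int_Ie^{i\pi t}\,dt. \tag{3.1}$$
Each bar contributes the positive number $\pi\int_I\sin\pi t\,dt$ to the real part.

We need four further observations.

- Elements of weight $1$ survive. This is Mukai's lemma.
- Nonzero elements of weight less than $1$ are never boundaries. Say that such an element has *lifetime* at least $\ell$ if all differentials raising weight by less than $1+\ell$ vanish on it. By the Leibniz rule, the lifetime of a product is at least the smaller of the two lifetimes.
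- If $E$ is semistable, the weights of the survivors are the numbers $\lambda-\phi(E)$. Here $\lambda$ runs over the jumps of the filtrations of the spaces $\operatorname{Hom}(E,F[n])$ by the images of $\operatorname{Hom}(E,F[n]_{\ge\lambda})$. These weights vary continuously with the slicing.
- By Serre duality, exchanging $E$ and $F$ replaces surviving weights $x$ by $2-x$, and bars $I$ by $1-I$.

## 4. Orthogonal roots

Suppose $R=\{\pm\delta_1,\dots,\pm\delta_k\}$. At regular points near $y$, a semistable object $S_i$ of class $\delta_i$ is stable, because by (2.1) its stable factors have classes in $R$. So $S_i$ stays stable throughout a neighbourhood of $y$. Aligning their phases shows that $\operatorname{Hom}^*(S_i,S_j)=0$ for $i\ne j$.

Write $\xi(\delta_i)=r_ie^{i\pi\theta_i}$, where $\theta_i\in\mathbb R$ is the limiting phase of $S_i$. By (L1), the slicing $\mathcal P_\xi=\mathcal P_\theta$ depends only on $\theta\in\mathbb R^k$, and does so continuously. It has the following property.

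**(H)** For $s$ outside a countable set $\Theta$ independent of $\theta$, every object of $\mathcal P_\theta(s)$ is a direct sum of shifts of the $S_i$. Moreover, the shifts of the $S_i$ that lie in the heart $\mathcal P_\theta(s,s+1]$ are simple there.

For the second assertion, note that $\operatorname{Im}(e^{-i\pi s}Z_0)$ is nonnegative on the heart and positive on objects with a heavy constituent.

**Proposition 4.1.**

(a) *For any object $E$ and opposite regular directions $\xi_\pm$, we have $f(\xi_+)+f(\xi_-)\ge0$.*

(b) *For a test object, $\inf_{\xi\in T_0}f(\xi)/|\xi|\le-|w_P|$.*

*Proof.* Put $z_i=\chi(w(S_i),\overline{w(E)})$. Write $z_i=z_i^{\rm s}+z_i^{\rm b}$ for the contributions of survivors and bars in (3.1). Let $w'$ be the component of $w$ orthogonal to $P$ and $R$; it is independent of $\theta$. Orthogonal decomposition gives
$$f(\xi)=\operatorname{Re}\xi(w')+\tfrac12\sum r_i\operatorname{Re}z_i,\qquad \chi(w,\bar w)=-|w_P|^2+|w'|^2+\tfrac12\sum|z_i|^2. \tag{4.1}$$

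*Step 1: motion of the survivors.* Order the surviving weights for $(S_i,E)$ in each degree, and let $x(\theta)$ be one of them. Where $0<x<2$, property (H) forces $x+\theta_i\in\Theta$, so $x+\theta_i$ is locally constant. Continuity now implies that
$$x(\theta)=\min\big(2,\max(0,a-\theta_i)\big)$$
for a constant $a\in[-\infty,\infty]$. Since $\operatorname{Re}z_i^{\rm b}\ge0$,
$$\operatorname{Re}z_i\ge-\sum_a\cos\big(\pi\min(1,|a-1-\theta_i|)\big). \tag{4.2}$$

For opposite directions, the terms $\operatorname{Re}\xi_\pm(w')$ cancel, the radii $r_i$ agree, and $|\theta_i^+-\theta_i^-|\ge1$. For each $a$, the two corresponding cosines in (4.2) then have sum at most $0$. This proves (a).

*Step 2: products are independent.* Let $E$ be a test object and $F$ a twin. Compose basis elements for $(E,S_i)$ with basis elements for $(S_i,F)$, for all $i$. We claim that the products of weight less than $1$ are linearly independent on the first page.

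It suffices to treat maps $A\to B$ between fixed shifted factors with $0\le\phi(B)-\phi(A)<1$. Choose a heart as in (H) containing $A$ and $B$, and shift the $S_i$ into it. They are distinct simple objects. So $A\to\bigoplus\operatorname{Hom}(A,S_i)^*\otimes S_i$ is surjective, and $\bigoplus\operatorname{Hom}(S_i,B)\otimes S_i\to B$ is injective. The claim follows.

*Step 3: choice of $\theta$.* Two surviving weights $x,x'$ for $(S_i,E)$ satisfy $x'-x\le1$. Otherwise Step 2 gives a nonzero product of weight $x+2-x'<1$ and infinite lifetime, contradicting $\operatorname{Hom}^*(E,F)=0$.

Suppose that there are survivors. By (L2), for a fixed large $s$ the object $E_{>s}$ lies in $\bigoplus_j\langle S_j\rangle$ for all $\theta$. For $\theta_i\gg0$, a given nonzero map $S_i[-n]\to E$ factors through $E_{>s}$. The $i$-th component of $E_{>s}$ is then nonzero, and its top HN factor gives a survivor of weight $0$. Dually, for $\theta_i\ll0$ there is a survivor of weight $2$.

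It follows that all the constants $a$ are finite and lie in an interval $[a_0,a_0+1]$. For $\theta_i\in[a_0-1,a_0]$ we have $z_i^{\rm s}=e^{-i\pi\theta_i}\sum e^{i\pi a}$. We can therefore choose $\theta$ so that every $z_i^{\rm s}$ is real and nonpositive. Put $r_i=\max(0,-\operatorname{Re}z_i)$. The numbers $z_i$ and $z_i^{\rm b}$ have equal imaginary parts, and $\operatorname{Re}z_i\le\operatorname{Re}z_i^{\rm b}$. Hence
$$|z_i|^2\le|z_i^{\rm b}|^2+r_i^2. \tag{4.3}$$

*Step 4: the contribution of the bars.* Let $I,I'$ be bars for $(S_i,E)$ with $d=\max I'-\min I>0$, and let $\ell$ be the smaller of their lengths. Multiply the initial elements of the bar $1-I'$ for $(E,S_i)$ and the bar $I$ for $(S_i,F)$. The product has weight $1-d$ and lifetime at least $\ell$.

By Step 2, for almost every $t\in(0,1)$, the number of bars for $(E,F)$ containing $t$ is at least the number of these intervals $[1-d,1-d+\ell]$ containing $t$. There are no survivors for $(E,F)$. So, by (3.1), each pair $(I,I')$ contributes to $\chi(w,\bar w)$ at least
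$$\pi\int_{\max(0,d-\ell)}^{d}\sin\pi t\,dt\ \ge\ \pi^2\iint_{t\in I,\ t'\in I',\ t<t'}\cos\pi(t'-t)\,dt\,dt'.$$
To check this inequality, integrate the right side first over the longer bar and discard the nonpositive boundary term.

Summing over all ordered pairs gives $\chi(w,\bar w)\ge\frac12\sum|z_i^{\rm b}|^2$. With (4.1) and (4.3),
$$|w'|^2+\tfrac12\sum r_i^2\ge|w_P|^2.$$
Take $\xi$ with these $r_i$ and $\theta_i$, and with remaining component Hermitian dual to $-w'$. Both $|\xi|^2$ and $-f(\xi)$ equal the left side. Making any zero radii slightly positive proves (b). ∎

**Corollary 4.2.** *For every $E$, the function $m_E$ is convex along each geodesic of $Y$ that meets no point of type $A_2$.*

*Proof.* Work in a small ball, which is convex. A direction opposite to a regular one is regular. So a geodesic with regular endpoints leaves $Y_0$ at only finitely many times. Lemma 2.2 and Proposition 4.1(a) give convexity along it. For arbitrary endpoints, approximate them by regular points at which the masses converge, and use lower semicontinuity. ∎

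## 5. Points of type $A_2$

Here $\rho=2$, the root system $R$ has type $A_2$ and spans $P^\perp$, and $E$ is a test object.

**Proposition 5.1.**

(a) *There are no opposite directions $\xi_\pm\in T$ with $f(\xi_-)\le0$ and $f(\xi_+)<0$.*

(b) *$\inf_{\xi\in T_0}f(\xi)/|\xi|\le-|w_P|$.*

We first study a piecewise linear analogue $g$ of $f$, and then deform $f$ towards it. Rotate $Z_0$ so that $0\notin\Theta$.

### 5.1. Hearts and the function $g$

A *tube* is a component of $\{\xi\in T_0:\operatorname{Im}\xi(\delta)\ne0\text{ for all }\delta\in R\}$. On a tube $e$, no semistable object has integer phase. So the aisle $\mathcal U_e=\mathcal P_\xi(>0)$ and the heart $\mathcal A_e=\mathcal P_\xi(0,1]$ are constant.

The tube determines simple roots $\alpha_1,\alpha_2$, which we label equivariantly for the Weyl group. A simple root is not a sum of several positive roots. As in §4, the $\alpha_i$ are therefore the classes of stable spherical objects $S_i$, which are simple in $\mathcal A_e$.

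Let $H\in\mathcal A_e$ be the direct sum of the cohomology objects of $E$. Write
$$u=v(H)=u_P+g_1\alpha_1+g_2\alpha_2,\qquad g(\xi)=\operatorname{Im}\xi(u).$$
The coefficients $g_i(e)$ lie in $\frac13\mathbb Z$. They are bounded below, by the argument for (2.3). Put
$$h_i=\dim\operatorname{Hom}(S_i,H),\qquad h_i'=\dim\operatorname{Hom}(H,S_i),\qquad \chi_i=\chi(S_i,H)=2g_i-g_{3-i}.$$

Let $es_i$ be the tube reached by letting the phase of $S_i$ increase through $1$. This defines a transitive action of the braid group $B_3$ on tubes. The element $\Delta=s_1s_2s_1=s_2s_1s_2$ acts by rotating $\xi$ through the angle $\pi$.

Crossing from $e$ to $es_i$ tilts the heart at $S_i$. The aisle grows, $S_i[-1]$ becomes simple, and $u$ becomes $u-2h_i\alpha_i$. Crossing to $es_i^{-1}$ instead replaces $u$ by $u-2h_i'\alpha_i$. In both cases $g_{3-i}$ is unchanged, and
$$g_i(es_i)-g_i(e)=2h_i-\chi_i,\qquad g_i(es_i^{-1})-g_i(e)=2h'_i-\chi_i. \tag{5.1}$$

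If another object $F$ has total cohomology $H'$, there is a multiplicative spectral sequence $\operatorname{Ext}^*(H,H')\Rightarrow\operatorname{Hom}^*(E,F)$. Its only differential is $d:\operatorname{Hom}(H,H')\to\operatorname{Ext}^2(H,H')$.

**Lemma 5.2.** *Some coefficient $g_i(e)$ is negative.*

*Proof.* Suppose not, and choose $e$ minimizing $g_1+g_2$. By (5.1), $2h_i\ge\chi_i$ and $2h_i'\ge\chi_i$. Let $F$ be a twin. Then $\operatorname{Ext}^1(H,H')=0$, and $d$ is an isomorphism.

We claim that neither $S_i$ is a direct summand of $H$. Suppose that $S=S_i$ is one. Then $\operatorname{Ext}^1(S,H')=0$, so $\chi_i=h_i+h'_i$ and hence $h_i=h_i'$. We shall find nonzero homogeneous maps $\varpi:H\to S$ and $\iota:S\to H'$ with $d(\iota\varpi)=0$. This is impossible, because $S$ is simple and so $\iota\varpi\neq 0$.

The differentials on $\operatorname{Ext}^*(S,H')$ and $\operatorname{Ext}^*(H,S)$ map between spaces of equal dimension. If $\operatorname{Hom}^*(S,E)\ne0$, both have kernels, and we take $\iota$ and $\varpi$ there.

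Otherwise both are isomorphisms. Let $\varepsilon$ generate $\operatorname{Ext}^2(S,S)$. Since $S$ is a summand, multiplication by $\varepsilon$ is nonzero on $\operatorname{Hom}(S,H')$. The operator $d^{-1}\varepsilon$ shifts the cohomological index, so it is nilpotent. A nonzero element $\iota$ in both its image and its kernel satisfies $\iota\varepsilon=0$ and $d\iota=\iota'\varepsilon$ for some $\iota'$. Similarly choose $\varpi$ with $\varepsilon\varpi=0$ and $d\varpi=\varepsilon\varpi'$. The Leibniz rule gives $d(\iota\varpi)=0$. This proves the claim.

Let $J\subset\operatorname{Hom}(H,H')$ and $J'\subset\operatorname{Hom}(H',H)$ be spanned by the maps factoring through $S_1$ or $S_2$. Both have dimension $\sum h_ih'_i$. By the claim, all composites $S_i\to H\to S_j$ and $S_i\to H'\to S_j$ vanish. The Leibniz rule and cyclicity of the Serre trace show that $dJ$ annihilates $J'$.

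Put $\chi_i^+=\max(0,\chi_i)$. Since $d$ is an isomorphism,
$$\chi(u,u)=2\dim\operatorname{Hom}(H,H')\ge4\sum h_ih_i'\ge\sum(\chi_i^+)^2.$$
On the other hand, $u_R=g_1\alpha_1+g_2\alpha_2$ satisfies
$$g_1^2+g_2^2\le|u_R|^2=\sum g_i\chi_i\le\sum g_i\chi_i^+.$$
By Cauchy–Schwarz, $|u_R|^2\le\sum(\chi_i^+)^2\le\chi(u,u)=|u_R|^2-|u_P|^2$. This is a contradiction, because $\operatorname{Im}Z_0(u)>0$. ∎

### 5.2. The negative set of $g$ is connected

The spectral sequence for $(S_i,E)$ gives
$$2h_i-\chi_i=\dim\operatorname{Hom}^*(S_i,E)-2\dim V, \tag{5.2}$$
where $V$ consists of the maps $S_i\to E[n]$ that factor through an object of $\mathcal U_e[2]$. So the first increment in (5.1) weakly decreases when the aisle grows and $S_i$ is kept fixed.

By (L1), $\mathcal U_{e\Delta}[1]\subset\mathcal U_e$. Also $\mathcal U_e\subset\mathcal U_{es_2s_1}$. The second simple object of $e\Delta$ is $S_1[-1]$, and that of $es_2s_1$ is $S_1$. Writing $\partial_i(e)=g_i(es_i)-g_i(e)$, we obtain
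$$\partial_2(es_2s_1)\le\partial_1(e)\le\partial_2(e\Delta). \tag{5.3}$$
The same holds with the indices exchanged.

We now use the isomorphism $B_3\cong\widetilde{SL}_2(\mathbb Z)$. A *vector* will mean a lift of a primitive vector of $\mathbb Z^2$ to the universal cover of $\mathbb R^2\setminus0$. Write $\bar a$ for $a$ rotated by $+\pi$. A *basis* is a pair $(a,b)$ of determinant $1$, with $b$ ahead of $a$ by an angle less than $\pi$. Linear combinations are lifted so that the pairs written below are bases.

The group $B_3$ acts simply transitively on bases, by
$$(a,b)s_1=(a+b,b),\qquad (a,b)s_2=(a,b-a),\qquad (a,b)\Delta=(b,\bar a).$$
Parametrize the tubes equivariantly by bases. Then $g_1(a,b)=G_1(a)$ and $g_2(a,b)=G_0(b)$ for functions $G_0,G_1$ of one vector. Define $G_n$ for all $n\in\mathbb Z$ by $G_{n+2}(a)=G_n(\bar a)$. For a basis put $D_n(a,b)=G_n(b)-G_n(a)$.

The tube $(a,b)\Delta^n$ has coefficients $G_{n+1}(a)$ and $G_n(b)$. Formula (5.1) with $h_i\ge0$, and the two inequalities (5.3), become
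$$G_{n+1}(a)+G_{n+1}(a+b)\ge G_n(b), \tag{5.4}$$
$$D_n(a,b)\le D_{n+1}(a,b), \tag{5.5}$$
$$D_{n+1}(a-b,a)\le D_n(a,a+b). \tag{5.6}$$

We need a strengthening of (5.6). If $(a,b)$ and $(b,c)$ are bases with $a+c=kb$ and $k\ge2$, then
$$D_{n+1}(a,b)\le D_n(b,c). \tag{5.7}$$
For $k=2$ this is (5.6). For $k>2$, repeated use of (5.5) and (5.6) gives
$$D_n(c,c-b)=D_{n+2}\big(a-kb,\,a-(k-1)b\big)\le D_{n+1}(a-b,a).$$
Thus either $G_n(c-b)\le G_n(c)$ or $G_{n+1}(a-b)\le G_{n+1}(a)$. In either case (5.7) follows from the case $k-1$.

Let $\Gamma$ be the graph whose vertices are the pairs $(n,a)$, with $(n+2,a)$ identified with $(n,\bar a)$. Join $(n+1,a)$ to $(n,b)$ when $(a,b)$ is a basis. Give $(n,a)$ the value $G_n(a)$, and extend linearly over the edges.

**Lemma 5.3.** *The subset of $\Gamma$ where this function is negative is nonempty and connected.*

*Proof.* It is nonempty by Lemma 5.2. Each component contains a *pit*: a vertex whose value is negative and no larger than the values of its neighbours. It suffices to show that two distinct pits are adjacent. By (5.4),
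$$G_n(a)\ge0\quad\text{if $(n,v)$ is a pit and $(v,a)$ or $(a,v)$ is a basis.} \tag{5.8}$$
All our inequalities are invariant under shifting $n$. So write the two pits as $(1,v)$ and $(n,v')$, with $v'$ ahead of $v$ by an angle in $[0,\pi)$.

Suppose first that $v'\ne v$. Exchanging the pits replaces $n$ by $-n$, so we may assume $n\ge0$. Take the Hirzebruch–Jung sequence $v=v_0,\dots,v_l=v'$. Consecutive terms form bases, and $v_{j-1}+v_{j+1}=k_jv_j$ with $k_j\ge2$.

By (5.8), $D_1(v_0,v_1)>0$ and $D_n(v_{l-1},v_l)<0$. By (5.5) and (5.7), the first inequality implies $D_n(v_{l-1},v_l)>0$, unless $l=1$ and $n=0$. In that remaining case the pits are adjacent.

Suppose now that $v'=v$. We may assume $n\ge2$. Put $\lambda_j=G_j(v)$, and let $\mu_j$ be the minimum of $G_j(a)$ over the bases $(v,a)$. Applying (5.5) to $(v,a)$ and $(a,\bar v)$ gives
$$\lambda_{j+1}-\lambda_j\le\mu_{j+1}-\mu_j\le\lambda_{j+3}-\lambda_{j+2}.$$
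By (5.4), $\lambda_1+G_1(a)\ge G_0(a-v)$ and $G_0(a-v)+\lambda_2\ge G_1(a)$. Hence
$$0<-\lambda_1\le\mu_1-\mu_0\le\lambda_2.$$
It follows that $\lambda_2>0$ and that the sequence $(\lambda_j)_{j\ge1}$ is increasing. So $(n,v)$ is not a pit, a contradiction. ∎

### 5.3. Proof of Proposition 5.1

For $0<r\le1$, put $L_r(x+iy)=rx+iy$. Let $\mathcal P_{r,\xi}=L_r\cdot\mathcal P_{L_r^{-1}\xi}$, where $L_r$ is lifted to $\widetilde{GL}{}_2^+(\mathbb R)$ by continuity from $r=1$. This is the limit slicing for the arc $L_rZ_0+t\xi$. Put $f_r(\xi)=\operatorname{Re}\xi(w_{r,\xi})$, so that $f_1=f$. Summing over constituents,
$$f_r(\xi)=\sum_{\rm heavy}\operatorname{Re}\big(e^{-i\pi\phi}\xi(v)\big)+\sum_{\rm light}|\xi(v)|. \tag{5.9}$$

As $(r,\xi)$ varies, the filtration changes only when two phases cross, among the phases of the $\xi(\delta)$ and the finitely many heavy phases of $E$. As in Lemma 2.2, $w_{r,\xi}$ is continuous. On $T_0$, the function $f_r$ is convex along straight segments, with derivative $\operatorname{Re}\dot\xi(w_{r,\xi})$. Extend $f_r$ to $T$ as a lower semicontinuous envelope.

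*Step 1: $f_r$ away from the apex.* Let $\tau\ne0$ be a non-regular point of $T$. It vanishes on exactly one pair of roots $\pm\delta$, and near $\tau$ the cone looks like $\mathbb C\times K$.

Along a ray $\tau+t\eta$, the filtrations for $\mathcal P_{r,\tau+t\eta}$ stabilize as $t\to0$. They define a limit slicing that depends continuously on the phase $\theta$ of $\eta(\delta)$, and on nothing else in $\eta$. The object of class $\delta$ stays stable, since its mass is smaller than that of any other stable class.

Enlarge $\Theta$, formed now with $L_rZ_0$, by the phases of the nonzero numbers $\tau(\delta')$, $\delta'\in R$. Then (H) holds, with $k=1$. For simplicity in the heart, apply the positivity argument first to $L_rZ_0$ and then to $\tau$. Property (L2), with "light" now referring to $\pm\delta$, follows from (H).

These are the only properties used in the proof of Proposition 4.1, and (4.2) supplies the lower bound in (L3). So that proof, and the proof of Corollary 4.2, apply to $f_r$. At regular points they apply with $k=0$. We obtain:

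- $f_r$ is convex along segments that avoid the apex.
- At each nonzero point, the infimum of the derivatives of $f_r$ in unit directions is at most $-|(w_{r,\xi})_P|$.

The number $|(w_{r,\xi})_P|$ is independent of $\xi$. It is bounded below by a constant $\kappa>0$ independent of $r$, since
$$\sqrt2\,|(w_{r,\xi})_P|\ge\sum|L_rZ_0(v)|\ge\sum|\operatorname{Im}Z_0(v)|.$$

*Step 2: the limit $r\to0$.* When $r$ varies, only the heavy phases in (5.9) move. Their velocities are bounded uniformly, because $0\notin\Theta$. Also $\sum_{\rm heavy}|v|\le m_E(y)/c$. Hence
$$|f_r(\xi)-f_{r'}(\xi)|\le C|r-r'|\,|\xi|. \tag{5.10}$$
So $f_0=\lim_{r\to0}f_r$ exists, and is convex along segments that avoid the apex.

On a tube, the heart $\mathcal P_{r,\xi}(0,1]$ does not depend on $r$, and the heavy phases tend to $\frac12+\mathbb Z$. By (5.9), $f_0\ge g$ on each tube, with equality when $\xi$ is purely imaginary.

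*Step 3: negative classes.* Fix $r\in[0,1]$. Call two points of $\{f_r<0\}$ equivalent if the segment between them avoids the apex.

This relation is transitive. Suppose $\xi_1\sim\xi_2\sim\xi_3$, and move $\xi$ along $[\xi_2,\xi_3]$. The condition $\xi_1\sim\xi$ is open. When it holds, $f_r\le\max_j f_r(\xi_j)<0$ on $[\xi_1,\xi]$, so the condition is also closed, by lower semicontinuity.

Each class is a convex set on which $f_r$ is convex, and is open and closed in $\{f_r<0\}$. Put
$$\Psi_r(\xi)=f_r(\xi)+\tfrac12|\xi|^2.$$
This function is strongly convex on each class, because $T$ is CAT(0), and its infimum there is finite and negative. So minimizing sequences are Cauchy, and each class contains exactly one local minimum of $\Psi_r$. Conversely, by homogeneity, a nonzero local minimum satisfies $f_r(\xi)=-|\xi|^2$. Thus the classes correspond bijectively to the set $\Lambda_r$ of nonzero local minima of $\Psi_r$.

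*Step 4: there is one class for $r=0$.* The purely imaginary points of a tube form a sector. The closed sectors of $e$ and $es_i$ share a boundary ray in $T$. So the cone over $\Gamma$ maps continuously to $T$, and $f_0$ is at most the corresponding piecewise linear function there. By Lemma 5.3, the negative part of this cone is nonempty and lies in one class.

Every class contains a point $\xi$ of some tube. By Step 2, $f_0(i\operatorname{Im}\xi)=g(\xi)\le f_0(\xi)<0$. The segment from $\xi$ to $i\operatorname{Im}\xi$ lies in the tube. So every class equals the one just found, and $|\Lambda_0|=1$.

*Step 5: continuation.* Let $\xi\in\Lambda_r$. On the closed ball of radius $|\xi|/2$ about $\xi$, every $\Psi_{r'}$ is strongly convex, and
$$\Psi_r\ge\Psi_r(\xi)+\tfrac12\operatorname{dist}(\xi,\cdot)^2.$$
In particular, the ball contains no other point of $\Lambda_r$. Suppose $C|r-r'|\le|\xi|/500$. By (5.10), the minimum of $\Psi_{r'}$ on the ball lies within $|\xi|/10$ of $\xi$, and so belongs to $\Lambda_{r'}$.

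For $r>0$, Step 1 gives $|\xi|\ge\kappa$ for every $\xi\in\Lambda_r$. We therefore get injections $\Lambda_r\to\Lambda_{r'}$ whenever $r>0$ and $C|r-r'|\le\kappa/500$. So $|\Lambda_r|$ is constant on $(0,1]$, and is at most $|\Lambda_0|=1$. The same perturbation, applied to the point of $\Lambda_0$, shows that it is not zero.

*Step 6: conclusion.* Thus $\Lambda_1=\{\xi_*\}$. We have $f(\xi_*)=-|\xi_*|^2$, and $|\xi_*|\ge|w_P|$ by Step 1. Approximating $\xi_*$ by regular points proves (b).

For (a), Step 1 shows that $\xi_-$ is a limit of points where $f<0$. These points are all equivalent to $\xi_+$. By convexity and lower semicontinuity, $f<0$ in the interior of $[\xi_-,\xi_+]$. So this segment avoids the apex. ∎

## 6. Proof of Theorem 1.1

**Proposition 6.1.** *Let $E$ be a test object. The sublevel sets $\{m_E\le a\}$ in $Y$ are closed and convex. At each $y\in Y$, the infimum of the derivatives of $m_E$ in regular unit directions is at most $-m_E(y)/\sqrt2$.*

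*Proof.* The second assertion follows from Propositions 4.1(b) and 5.1(b), with (2.2).

A geodesic segment meets finitely many points of type $A_2$. Between them, $m_E$ is convex by Corollary 4.2. It is continuous at them, as one sees by approximating with regular radial segments. By (2.3) and Proposition 5.1(a), a nonnegative left derivative at such a point cannot be followed by a negative right derivative. So once the derivative is nonnegative it remains so. Hence sublevel sets are convex. They are closed by lower semicontinuity. ∎

Write $\mathbf v=(0,0,1)$. For the plane $P$ of $e^{\beta+i\omega}$, we have $|\mathbf v_P|=|\mathbf v_{P^\perp}|=1/\sqrt{\omega^2}$.

### 6.1. Contractibility

Take $\Phi=\mathrm{id}$ and $p\in X^\circ$. Choose an integral ample class $\omega$ with $\omega^2>2$, and let $P_0$ be the plane of $\sigma_{0,\omega}$. Let $y,y'\in Y_0$ both lie over the image of $\sigma_{0,\omega}$ in $M$. We show that $y=y'$.

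The object $\mathcal O_p$ is stable at $y$ and $y'$. By Proposition 6.1, along $[y,y']$ we have
$$|\mathbf v_P|\le m_{\mathcal O_p}\le1/\sqrt{\omega^2}<1/\sqrt2.$$
A root $\delta\perp P$ then satisfies $|(\delta,\mathbf v)|<1$, so it has rank zero. Thus the lattice spanned by $R$ embeds as a negative definite sublattice of $NS(X)$, and has rank less than $\rho$. So the segment meets no point of type $A_2$, and all masses are convex along it.

Let $v_1,v_2\in N$ span $P_0$, and choose $\sigma_{0,\omega}$-semistable objects $E_j$ of class $v_j$. Everywhere on $Y$,
$$m_{E_j}\ge|(v_j)_P|\ge\sqrt{v_j^2},$$
and equality in the second inequality forces $v_j\in P$. Both inequalities are equalities at $y$ and $y'$, hence along the whole segment. So the segment lies in the discrete fibre over $P_0$, and $y=y'$.

Therefore $M=Y_0$. By Proposition 2.1, $M$ and $\Sigma$ are contractible.

### 6.2. Making the masses of point objects small

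Shifts, automorphisms, tensor products with line bundles, and the twists $T_{\mathcal O_C(n)}$ for $(-2)$-curves $C$ preserve $\Sigma$ [Ha, §7]. Every element of $O^+$ is induced by an autoequivalence preserving $\Sigma$ [Ha, Proposition 7.9]. By [HMS2], it remains to show that each $\Phi\in\operatorname{Aut}^0\mathcal D$ preserves $\Sigma$. Put $F_p=\Phi(\mathcal O_p)$ and $m_p=m_{F_p}$.

**Lemma 6.2.** *There is $y\in Y_0$ with $\sup_{p\in X^\circ}m_p(y)<1/3$.*

*Proof.* First, $\sup_pm_p$ is finite at every point of $Y_0$. Resolve the diagonal by sums of exterior products of line bundles, restrict to $\{p\}\times X$, and truncate. This exhibits $\mathcal O_p$ as a direct summand of a bounded complex whose terms do not depend on $p$. Mass is additive on direct sums and subadditive in triangles [Ik], so finiteness follows.

Fix $y_0\in Y_0$ and $b\ge\max(1,\sup_pm_p(y_0))$. For a subset $Q\subset X^\circ$ with $n$ elements, put
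$$G=\Big(\sum_{p\in Q}m_p^n\Big)^{1/n}.$$
Then $G$ is lower semicontinuous, and $G(y_0)\le2b$.

At any $y$, the directional derivatives of $G$ are those of $\sum c_pm_p$, where $c_p=(m_p(y)/G(y))^{n-1}$. Also $\sum c_pm_p(y)=G(y)$. Approximate the $c_p$ from above by rationals, and apply Proposition 6.1 to the corresponding test object. The lower bound in (2.3) controls the error. We find a unit direction in which $\log G$ has derivative less than $-1/2$.

Ekeland's variational principle, applied to $\log\max(G,1/4)$ with constant $1/2$, now gives a point with $G\le1/4$ within distance $2\log(8b)$ of $y_0$. This radius does not depend on $Q$.

Thus every finite intersection of the closed convex sets $\{m_p\le1/4\}$ meets a fixed ball. In a complete CAT(0) space, the nearest points of these intersections to $y_0$ form a Cauchy net. Its limit $y_1$ satisfies $m_p(y_1)\le1/4$ for all $p\in X^\circ$.

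Finally, take a short regular radial segment from $y_1$. The $m_p$ are convex on it, and uniformly bounded at its other end. Its points sufficiently close to $y_1$ have the required property. ∎

### 6.3. Invariance of $\Sigma$

The plane of $y$ is that of some $e^{\beta+i\omega}$, with $\omega$ in the positive cone and $\omega^2>9$. A small perturbation changes all masses by factors uniformly close to $1$, so we may assume that $\omega$ is orthogonal to no root of $NS(X)$.

Compose $\Phi$ with twists $T_{\mathcal O_C(-1)}$ and a deck transformation. These preserve $\Sigma$ and $\mathbf v$. We may thus assume that $\omega$ is ample, and that each $F_p$, $p\in X^\circ$, has normalized mass less than $1/3$ for $\sigma_{\beta,\omega}$.

*The stable factors are shifts of torsion sheaves.* A stable object $A$ of mass less than $1/3$ satisfies
$$|(v(A),\mathbf v)|\le\tfrac19+\tfrac13\sqrt{2+\tfrac19}<1,$$
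so it has rank zero. Shift $A$ into the heart, and replace $\omega$ by $t\omega$ with $t\ge1$. The heart does not change, and the normalized mass of $A$ does not increase.

At a first wall, the stable factors of $A$ would again have rank zero. But alignment of rank-zero classes does not depend on $t$. So $A$ stays stable for all $t$.

If $H^{-1}(A)\ne0$, the phase of the proper subobject $H^{-1}(A)[1]$ tends to $1$. However, either the phase of $A$ tends to $1/2$, or $A$ has phase $1$ and is simple. Hence $H^{-1}(A)=0$, and $A$ is a torsion sheaf.

Call an irreducible curve $C$ *small* if $\omega\cdot C<\frac13\sqrt{\omega^2}$. All curves in the support of $F_p$ are small. By the Hodge index theorem, a sum of at most three small curves has square at most $0$.

*Case 1: there is no small $(-2)$-curve.* Each HN factor $A$ of $F_p$ has $v(A)^2=c_1(A)^2\ge0$, so $\dim\operatorname{Ext}^1(A,A)\ge2$. These classes have weight $1$, so they survive in the two-dimensional space $\operatorname{Ext}^1(F_p,F_p)$. Therefore $F_p$ is semistable. Being a shifted torsion sheaf of class $\mathbf v$, it is a shifted skyscraper. In this case put $C=\emptyset$.

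*Case 2: there is a small $(-2)$-curve $C$.* Since $\chi(\mathcal O_X,\mathcal O_C)=1$, condition 2 fails, and so $\rho=2$. Another small curve $C'$ would span a hyperbolic lattice with $C$. If $C'^2=0$, then $(C+2C')^2\ge2$. If $C'^2=-2$, then $C\cdot C'\ge3$, and $(C+C')^2\ge2$. Both are impossible, so $C$ is the only small curve.

The support of $F_p$ is connected. So $F_p$ is supported either in $C$ or at one point. In the latter case it is a shifted skyscraper [Hu, Lemma 4.5].

*Conclusion.* In either case, let $q\in X\setminus C$. A point $p$ lies in the support of $\Phi^{-1}(\mathcal O_q)$ if and only if $q$ lies in the support of $F_p$. This happens for at most one $p\in X^\circ$. So the support of $\Phi^{-1}(\mathcal O_q)$ is countable, hence finite, and this object is a shifted skyscraper.

We obtain an injective morphism $X\setminus C\to X$. It is birational, so it extends to an automorphism of the K3 surface $X$. After composing with this automorphism and a shift, we have $\Phi(\mathcal O_q)\cong\mathcal O_q$ for all $q\notin C$.

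If $C\ne\emptyset$, then $\Phi$ preserves the subcategory of objects supported on $C$. By the Key Proposition of Ishii–Uehara [IU], after composing with twists $T^{\pm1}_{\mathcal O_C(n)}$, any autoequivalence of that subcategory sends the skyscrapers on $C$ to shifted skyscrapers.

So, up to autoequivalences preserving $\Sigma$, the functor $\Phi$ sends every skyscraper to a shifted skyscraper. It is then a composite of a shift, an automorphism and a line bundle twist [Hu, Corollary 5.23], and therefore preserves $\Sigma$.

Bridgeland's covering theorem now identifies $\operatorname{Aut}^0\mathcal D$ with $\pi_1(\Omega_0)$. This group acts freely on the contractible finite-dimensional manifold $\Sigma$, so it is torsion-free. Theorem 1.1 is proved. ∎
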